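# Formality and Hodge degeneration for arbitrary intersections of Kähler Lagrangians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the dg category of half-canonical bundles on the compact Kähler Lagrangians of a holomorphic symplectic manifold is formal, and that its canonical quantization is a trivial deformation. No condition is imposed on the intersections. We also prove a Hodge-to-de Rham degeneration theorem for compact Lagrangian intersections with arbitrary singularities.

## 1. Results

Let $X$ be a holomorphic symplectic manifold of dimension $2n$. Put $k_0=\mathbb C[[\hbar]]$ and $k=\mathbb C((\hbar))$. Let $\mathcal A$ be the canonical $k_0$-algebroid quantizing $\mathcal O_X$ [K2, PS], and put $\mathcal W=\mathcal A[\hbar^{-1}]$.

A *brane* is a closed connected complex Lagrangian submanifold $L$ with a chosen square root $K_L^{1/2}$. D'Agnolo and Schapira [DS] quantize it by a canonical $\hbar$-torsion-free $\mathcal A$-module $\mathcal L_0$ with $\mathcal L_0/\hbar\mathcal L_0=K_L^{1/2}$. Put $\mathcal L=\mathcal L_0[\hbar^{-1}]$. A set of branes spans three dg categories:
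$$\mathsf D(L,M)=\mathrm{RHom}_{\mathcal O_X}(K_L^{1/2},K_M^{1/2}),$$
$$\mathsf Q_0(L,M)=\mathrm{RHom}_{\mathcal A}(\mathcal L_0,\mathcal M_0),\qquad \mathsf Q(L,M)=\mathrm{RHom}_{\mathcal W}(\mathcal L,\mathcal M).$$

### Previous results

* Gunningham and Safronov [GS] proved that $R\mathcal Hom_{\mathcal W}(\mathcal L,\mathcal M)[n]\simeq P_{L,M}\otimes k$. Here $P_{L,M}$ is the perverse sheaf of vanishing cycles on $L\cap M$ from [BBDJS, Bu].
* Mladenov proved formality for one compact Kähler brane [Ml1]. He then proved that $\mathsf D$ and $\mathsf Q$ are formal for countable sets of compact Kähler branes with *pairwise clean* intersections [Ml2]. This is the counterpart of Smith's formality conjecture for Fukaya categories [SV]. Beyond the clean case, he conjectured that $\mathsf Q$ is formal for compact branes when the weight filtration on its cohomology is *pure* [Ml2, §1.2].
* Freeness of $\mathrm{Ext}_{\mathcal A}(\mathcal L_0,\mathcal M_0)$ over $k_0$ is the analogue of Hodge-to-de Rham degeneration. It was known for clean intersections [Ml1, Ml2], and for the zero section and the graph of $df$ in $T^*Y$ when $\mathrm{Crit}(f)$ is compact. The latter case is due to Barannikov and Kontsevich in the quasi-projective setting (see [Sab1]) and to Mochizuki for Kähler $Y$ [Mo2]. Behrend and Fantechi [BF] proposed a Hodge theory of this kind for all Lagrangian intersections, using their virtual de Rham complex where we use $P_{L,M}$.

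### New results

**Theorem A.** Let $L,M$ be branes such that $L\cap M$ is compact and has a Kähler neighbourhood in $L$. Then every $\mathrm{Ext}^w_{\mathcal A}(\mathcal L_0,\mathcal M_0)$ is free of finite rank over $k_0$. Consequently
$$\dim \mathrm{Ext}^w_{\mathcal O_X}(K_L^{1/2},K_M^{1/2})=\dim \mathbb H^{w-n}(L\cap M,P_{L,M}).$$

**Theorem B.** For any set of compact Kähler branes there is a quasi-equivalence
$$\mathsf Q_0\simeq H^*(\mathsf D)\otimes_{\mathbb C}k_0$$
which is the identity on objects. The right side has zero differential. Hence $\mathsf D$ and $\mathsf Q$ are formal, and $\mathsf Q\simeq \mathsf D\otimes_{\mathbb C}k$.

Theorem B proves Mladenov's conjecture for Kähler branes, in particular whenever $X$ is Kähler, and shows that purity is unnecessary. The Kähler hypothesis cannot be dropped from either theorem, as the zero section over the Iwasawa manifold shows.

### Method

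The key idea of [DS] is to lift a Lagrangian to a contactification and to normalize its quantization by half-forms. We use both parts.

The contact variable provides the operator $\hbar\partial_\hbar$. It yields a global $V$-filtration even though there is no global function $f$.

The half-form normalization lets us glue a sheaf of $C^\infty$ microfunctions which receives every $\mathcal L\otimes\overline{\mathcal L}$. This sheaf polarizes the graded pieces of the $V$-filtration. It also defines a complex conjugation at the dg level, in the spirit of Kashiwara's conjugation functor [K1]. We finish with a weight argument in the tradition of [DGMS] and Kaledin's formality in families [Ka].

## 2. Frames

The standard algebra on $T^*\mathbb C^n$ is $\mathcal O[[\hbar]]$ with the Leibniz product, in which $\xi_\nu=\hbar\partial_\nu$. For holomorphic $f(x)$, the module $\mathcal O[[\hbar]]e^{-f/\hbar}$ is supported on the graph $\xi=-df$. It has a Koszul resolution on the operators $\hbar\partial_\nu+\partial_\nu f$. The operator $\theta=\hbar\partial_\hbar$ acts on $\mathcal O((\hbar))e^{-f/\hbar}$, and on the algebra by commutator.

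Fix finitely many branes $L_i$ and restrict all sheaves to $\Lambda=\bigcup L_i$. This does not change the morphism complexes. We use [DS] in the following form.

**Proposition 2.1.** Take Darboux coordinates near $z\in\Lambda$ in which each $L_i$ through $z$ is a graph. There is an identification, called a *frame*, of $\mathcal A$ with the standard algebra and of $\mathcal L_{i,0}$ with $\mathcal O[[\hbar]]e^{-f_i/\hbar}$. Frames have the following properties.

* **(F1)** $f_i=f_j$ on $L_i\cap L_j$, and $e^{-f_i/\hbar}$ reduces modulo $\hbar$ to a square root of $dx_1\wedge\dots\wedge dx_n|_{L_i}$.
* **(F2)** A change of frame carries $\theta$ to $\theta+E$, where $E\in\hbar^{-1}\mathcal A$ is the same for the algebra and for all the modules.
* **(F3)** Changes of frame satisfy the cocycle condition up to the action of sections of $1+\hbar\mathcal A$.

*Proof.* A neighbourhood of $\Lambda$ has a contactification in which $\Lambda$ lifts homeomorphically to a Legendrian subvariety, and this pair is unique near $\Lambda$. See [DS, §8] for one Lagrangian and [DK, Proposition 2.5.3] in general.

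By [DS, §§5, 6, 9], after formal completion $\mathcal W$ is the centralizer of $\partial_t=\hbar^{-1}$ in Kashiwara's microdifferential algebroid. Its gluing cocycle has principal symbol $1$, which gives (F3).

The $\mathcal L_i$ are simple microdifferential modules of one common order. In a contact chart they are therefore generated by $\partial_t^c\delta(t-f_i)$, with $c$ independent of $i$. We call this generator $e^{-f_i/\hbar}$. The identification of $\mathcal L_{i,0}/\hbar$ with $K_{L_i}^{1/2}$ sends a generator to a representative of its symbol, which here is a constant times $\sqrt{dx}$. Rescaling gives (F1).

Finally, $\theta$ is $\partial_tt$ plus a constant independent of $i$. A quantized contact transformation fixing $\partial_t$ changes $t$ by a section of $\mathcal A$. This gives (F2). ∎

A frame is *adapted* to $L_i$ if $f_i=0$. Such frames exist at every point of $L_i$.

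We also use the following facts from [KS]. For compact intersections, $H^*\mathsf Q_0(L,M)$ is finitely generated over $k_0$, and
$$\mathsf Q_0\otimes^{\mathbf L}_{k_0}\mathbb C\simeq\mathsf D,\qquad \mathsf Q_0\otimes_{k_0}k\simeq \mathsf Q. \tag{2.1}$$
The stalks of $R\mathcal Hom_{\mathcal W}(\mathcal L,\mathcal M)$ have finite-dimensional cohomology over $k$.

## 3. The global V-filtration

Let $L,M$ be among the $L_i$, with $Z=L\cap M$ compact. Restrict sheaves to $L$, use frames adapted to $L$, and write $f$ for the function of $M$. Then $Z=\mathrm{Crit}(f)$ locally and $f|_Z=0$.

Following [KS], consider
$$\mathcal V=\{P\in\mathcal W: P\mathcal L_0\subset\mathcal L_0\}.$$
In a frame, $\mathcal V$ consists of the series $\sum\hbar^jp_j$ with $p_j\in(\xi)^{-j}$ for $j<0$. It is generated by $\mathcal A$ and the $\partial_\nu$, so it contains the ring $\mathcal D$ of differential operators in $x$.

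The quotient $\mathcal V/\hbar\mathcal V$ is globally the ring of differential operators on $K_L^{1/2}$. The operators $\theta$ of two adapted frames differ by a section of $\hbar\mathcal V$, since both send $\mathcal L_0$ into $\hbar\mathcal L_0$.

In a frame, let $B=\mathcal O[\hbar^{-1}]e^{-f/\hbar}$. This is the direct image of $\mathcal O$ under the graph embedding of $f$, with $\partial_t=\hbar^{-1}$ and $t=\hbar\theta$.

Let $V^\beta B$ be its decreasing Kashiwara–Malgrange filtration, indexed discretely by rational numbers [Sa1, §3]. Each step is finitely generated over $\mathcal D\langle t,\theta\rangle$, the operator $\theta-\beta$ is nilpotent on $\mathrm{gr}^\beta B$, and $e^{-f/\hbar}\in V^0B$.

For $\beta\neq1$ the map $\partial_t:\mathrm{gr}^\beta B\to\mathrm{gr}^{\beta-1}B$ is bijective. Hence
$$V^{\beta-1}B=\partial_tV^\beta B+\mathcal Oe^{-f/\hbar}\qquad(\beta\le1).$$
We can therefore define a filtration of $\mathcal M$ by
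$$V^\beta\mathcal M=V^\beta B\oplus\hbar\mathcal M_0\quad(\beta\le1),\qquad V^{\beta+1}\mathcal M=\hbar V^\beta\mathcal M .$$
This is the completion of Saito's microlocal $V$-filtration [Sa2]. Its steps are stable under $\mathcal D$ and $\theta$. We have $\mathcal M_0\subset V^0\mathcal M$, and $\mathrm{gr}^\beta\mathcal M=\mathrm{gr}^\beta B$ for $\beta<1$.

**Lemma 3.1.** Let $U$ be a decreasing, discretely indexed filtration of a stalk of $\mathcal M$ by $\mathcal D[\theta]$-submodules. Assume that $\hbar U^\beta=U^{\beta+1}$, that some step contains $\mathcal M_0$, and that $\theta-\beta$ is locally nilpotent on $\mathrm{gr}_U^\beta$. Then $V^\beta\subset U^\beta$ for all $\beta$. The same holds for $B[\hbar]$, with $\mathcal O[\hbar]e^{-f/\hbar}$ in place of $\mathcal M_0$.

*Proof.* Finite generation of $V^0B$ gives a constant $c$ with $V^{\beta+c}\subset U^\beta$ for all $\beta$. If $u\in V^\beta$, then $b(\theta)u\in V^{\beta+c}$ for some polynomial $b$ whose roots are all $\ge\beta$. But $b(\theta)$ is injective modulo $U^\beta$. ∎

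**Proposition 3.2.** The $V^\beta\mathcal M$ are $\mathcal V$-submodules and do not depend on the adapted frame.

*Proof.* Along the zero section, $\mathcal A=\mathcal O+\hbar\mathcal A+\sum_\nu\hbar\partial_\nu\mathcal A$. Iterating, any $P\in\mathcal A$ lies in $\mathcal D[\hbar]+\hbar^m\mathcal D\mathcal A$ for every $m$. If $u\in V^\beta\cap\hbar^{-p}\mathcal M_0$, it follows that $Pu\in V^\beta+V^{m-p}$. Taking $m$ large proves stability under $\mathcal A$, hence under $\mathcal V$.

Thus $\hbar\mathcal V$ acts by zero on the graded pieces, and $\theta$ may be replaced by the operator of any other adapted frame. Lemma 3.1 now gives both inclusions between the filtrations of two frames. ∎

Put $F_p\mathcal M=\hbar^{-p}\mathcal M_0$. For $0\le\alpha<1$ we obtain global filtered $\mathcal D_L$-modules
$$\mathcal N^\alpha=K_L^{-1/2}\otimes\mathrm{gr}^\alpha\mathcal M,$$
with nilpotent endomorphism $N=\theta-\alpha$. They are supported on $Z$, and only finitely many are nonzero. Locally they are the vanishing cycle modules $\mathrm{gr}^\alpha B$ with their Hodge filtration, up to a shift.

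## 4. The sheaf of microfunctions

Let $R$ be the ring of complex functions of $h\in(0,1]$ that are $O(h^{-m})$ for some $m$, modulo those that are $O(h^\infty)$. Borel summation with $\hbar\mapsto h$ makes $R$ a $k$-algebra. For a $k_0$-module $E$, let $\overline E$ be its complex conjugate, with the convention
$$\hbar\,\bar v=-\overline{\hbar v}.$$

Identify $T^*\mathbb C^n$ with the real cotangent bundle so that $e^{(\xi x-\bar\xi\bar x)/h}$ has frequency $\xi$. Let $\mathcal C$ be the sheaf of semiclassical microfunctions. Its stalk at $z$ consists of $h$-tempered families of distributions, modulo those whose semiclassical wave front set misses $z$.

The algebra $\mathcal S=C^\infty[[h]]$ of formal symbols acts on $\mathcal C$. Holomorphic symbols commute with antiholomorphic ones, so $\mathcal C$ is a module over $\mathcal W\otimes_k\overline{\mathcal W}\otimes_kR$. In a frame there are $\mathcal W\otimes_k\overline{\mathcal W}$-linear maps
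$$\sigma_i:\mathcal L_i\otimes_k\overline{\mathcal L_i}\to\mathcal C,\qquad u\otimes\bar v\mapsto u(x,h)\,\overline{v(x,-h)} .$$
Their values are WKB states with oscillating factor $e^{(\bar f_i-f_i)/h}$.

We use the standard local calculus of semiclassical Fourier integral operators (FIOs) with classical amplitudes [GuS, Z], allowing constant factors $e^{i\kappa/h}$. Every germ of real symplectomorphism has an elliptic FIO. Such an operator is an isomorphism on $\mathcal C$ and conjugates $\mathcal S$ to $\mathcal S$.

An FIO maps Lagrangian states to Lagrangian states. It transports their principal symbols as half-densities, and multiplies them by its own symbol and by the signature factor from stationary phase.

**Proposition 4.1.** The local sheaves $\mathcal C$ glue to a $\mathcal W\otimes_k\overline{\mathcal W}\otimes_kR$-module on $\Lambda$, in such a way that all the $\sigma_i$ are globally defined.

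*Proof.* Consider a change of frame at $z$, with algebra isomorphism $\Phi$ and module isomorphisms $\phi_i$. We claim that there is a unique elliptic FIO $T$ over the coordinate change which intertwines $\Phi\otimes\overline\Phi$ and satisfies
$$T\sigma_i=\sigma_i'(\phi_i\otimes\bar\phi_i)\quad\text{whenever } z\in L_i. \tag{4.1}$$

*Intertwining.* The map $\Phi$ is a coordinate change composed with a series of holomorphic differential operators. So $\Phi\otimes\overline\Phi$ extends to $\mathcal S$. The extension is multiplicative because products of holomorphic and antiholomorphic functions span all finite jets.

An automorphism of $\mathcal S$ that is the identity modulo $h$ is locally inner. Hence some elliptic FIO $T$ implements $\Phi\otimes\overline\Phi$. It is unique up to a scalar in $e^{i\mathbb R/h}\mathbb C[[h]]^\times$.

*Comparison with the $\sigma_i$.* The equations
$$(h\partial_\nu+\partial_\nu f)s=(h\bar\partial_\nu-\overline{\partial_\nu f})s=0$$
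determine a WKB state $s$ up to a scalar. Therefore (4.1) holds with a factor $c_i(h)\in e^{i\mathbb R/h}\mathbb C[[h]]^\times$ on the right. We must show that $c_i$ is independent of $i$.

Differentiating the kernel of $T$ shows that, on WKB states, $T(h\partial_h)T^{-1}=h\partial_h+Q$ with $Q\in h^{-1}\mathcal S$. Take $E$ as in (F2). The symbol $Q-E\otimes1-1\otimes\overline E$ commutes with $\mathcal W$ and $\overline{\mathcal W}$, so it is a scalar $q(h)$. Now apply $T$ to the identity
$$h\partial_h\,\sigma_i(u\otimes\bar v)=\sigma_i(\theta u\otimes\bar v+u\otimes\overline{\theta v}).$$
This gives $h\partial_hc_i+qc_i=0$. Thus $c_i/c_j$ is a constant.

Compute this constant from principal symbols at $z$. By (F1), the leading term of $\phi_i\otimes\bar\phi_i$ is transport of half-densities. So the leading coefficient of $c_i$ is the symbol of $T$ at $z$ times a signature factor.

We may write $T$ with a phase that is the imaginary part of a holomorphic phase. For every $i$, the Hessian in stationary phase is then the imaginary part of a nondegenerate complex quadratic form. It has signature zero. Hence $c_i=c_j$, and rescaling $T$ proves the claim.

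If the change of frame is the action of $a\in1+\hbar\mathcal A$, uniqueness gives $T=a\otimes\bar a$. Uniqueness and (F3) then give the cocycle condition for a module over the algebroid. ∎

**Proposition 4.2.** The maps $a\mapsto\sigma_j(a\otimes1)$ and $\bar b\mapsto\sigma_i(1\otimes\bar b)$ give isomorphisms
$$R\mathcal Hom_{\mathcal W}(\mathcal L_i,\mathcal L_j)\otimes_kR\ \xrightarrow{\sim}\ R\mathcal Hom_{\mathcal W\otimes\overline{\mathcal W}}(\mathcal L_i\otimes\overline{\mathcal L_j},\mathcal C)\ \xleftarrow{\sim}\ \overline{R\mathcal Hom_{\mathcal W}(\mathcal L_j,\mathcal L_i)}\otimes_kR .$$

*Proof.* By symmetry it suffices to treat the first map. Work at $z=(x_0,0)\in L_i\cap L_j$ in a frame adapted to $L_j$. The map is
$$(\Omega^\bullet((\hbar)),\ \hbar\partial+df_i)\otimes_kR\longrightarrow(\mathcal C\otimes\textstyle\bigwedge^{\bullet,\bullet},\ h\partial+df_i+h\bar\partial).$$

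*Step 1: the $\bar\partial$-complex.* Call a family negligible if it is $O(h^\infty)$ in $C^\infty$. Let $\mathcal T$ be the space of germs at $x_0$ of tempered families modulo negligible ones. The Dolbeault–Grothendieck homotopies are continuous and independent of $h$. So the $\bar\partial$-complex of $\mathcal T$ resolves the space $\mathcal O_R$ of moderate holomorphic families modulo negligible ones.

The kernel $\mathcal T'$ of $\mathcal T\to\mathcal C_z$ has acyclic $\bar\partial$-complex. Indeed, let $u$ be a cycle in it. Choose cutoffs $\psi(x)$ and $\chi(\xi)$, equal to $1$ near $x_0$ and $0$, such that $\chi(hD)\psi u$ is negligible. The Fourier multiplier $G=\bar\partial^*\Box^{-1}(1-\chi(hD))$ satisfies
$$\bar\partial G+G\bar\partial=1-\chi(hD).$$
By pseudolocality, $G\bar\partial(\psi u)$ is negligible near $x_0$, and $G\psi u$ lies in $\mathcal T'$. Thus $u=\bar\partial G\psi u$.

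The target is therefore quasi-isomorphic to $(\Omega_R^\bullet,h\partial+df_i)$.

*Step 2: extension of scalars.* For a polydisc $U\ni x_0$ put $K(U)=(\Omega^\bullet(U)[[\hbar]],\hbar\partial+df_i)$. Since the stalk cohomology over $k$ is finite-dimensional, there is a finite free graded $k_0$-module $E_0$, with zero differential, and a map $E_0\to K(U)$ that is a quasi-isomorphism on the stalk after inverting $\hbar$. Its cone $Y(U)$ is a complex of Fréchet–Montel spaces.

For each cycle $y\in Y(U)$, some $\hbar^my$ is exact on a smaller polydisc $U'$. By Baire's theorem and the open mapping theorem, one pair $(m,U')$ works for all cycles. Compact sets lift along surjections of Fréchet spaces, so a bounded family of cycles $y_h$ admits a bounded family of primitives of $\hbar^my_h$ on $U'$.

Let $Y^b$ be the complex of germs at $x_0$ of bounded families $(y_h)_{h\in(0,1]}$. We have shown that $Y^b[\hbar^{-1}]$ is acyclic.

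The operator $\hbar-h$ is injective on $Y^b$. Its image is the kernel of Borel summation $\sum\hbar^jy_{j,h}\mapsto\sum h^jy_{j,h}$. Indeed, if the sum is negligible, a preimage has the bounded coefficients $-h^{-j-1}\sum_{l\le j}h^ly_{l,h}$.

Hence the cokernel of $\hbar-h$ on $Y^b[\hbar^{-1}]$ is the cone of $E_0\otimes_{k_0} R\to\Omega_R^\bullet$. That cone is therefore acyclic. ∎

## 5. Hodge theory of the modules $\mathcal N^\alpha$

Return to the setting of §3.

### Orders of growth

In an adapted frame, let $\mathcal C^\gamma\subset\mathcal C|_L$ consist of the germs $s$ with $\langle s,\varphi\rangle=O(h^\gamma)$ for all test functions $\varphi$ supported near the base point. This condition depends only on the microfunction.

Let $T$ be a transition operator between adapted frames. It preserves the zero section, so stationary phase gives $T^t\varphi\sim e^{i\kappa/h}\sum h^j\varphi_j$. Pairing with the state $\sigma_L(1\otimes\bar1)=1$ and using (4.1) shows that $\kappa=0$ and that $\varphi_0$ is the pullback of $\varphi$ as a half-density. Transposition also shows that $\mathcal S$ preserves $\mathcal C^\gamma$.

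It follows that $\mathcal C^\gamma$ is a global $\mathcal V\otimes_{k_0}\overline{\mathcal V}$-submodule. For $\gamma<\gamma'\le\gamma+1$, the quotient $\mathcal C^\gamma/\mathcal C^{\gamma'}$ is globally the sheaf of families of distributional half-densities on $L$ that are $O(h^\gamma)$, modulo those that are $O(h^{\gamma'})$.

**Lemma 5.1.** There are global sesquilinear pairings $S_\alpha$ on the $\mathcal D_L$-modules $\mathcal N^\alpha$, with values in distributions, for which $N$ is self-adjoint. For some $\epsilon>0$, all $\alpha,\alpha'\in[0,1)$ at which $V$ jumps, and all $u\in V^\alpha\mathcal M$, $v\in V^{\alpha'}\mathcal M$, they satisfy
$$\sigma_M(u\otimes\bar v)\equiv\delta_{\alpha\alpha'}\,h^{2\alpha}S_\alpha(h^{2N}[u],[v])\pmod{\mathcal C^{\alpha+\alpha'+\epsilon}}. \tag{5.1}$$

*Proof.* Work in a frame. If $f\equiv0$, then $\mathcal N^0=\mathcal O$ and $S_0(u,v)=u\bar v$.

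Otherwise, take $u,v\in B[\hbar]$ and regard $\hbar$ as a complex number. Put
$$J_{u,v}(\hbar)=u(x,\hbar)\overline{v(x,-\hbar)}.$$
Tested against $\varphi(x)$, this is a sum of Fourier transforms of fibre integrals of $f$, multiplied by powers of $\hbar$ and $\bar\hbar$. By [Ba, BM] it has a termwise differentiable expansion as $\hbar\to0$:
$$J_{u,v}\sim\sum c_{a,b,l}(u,v)\,\hbar^a\bar\hbar^{\,b}\,(\log|\hbar|^2)^l/l! .$$
Here $a,b$ are rational with bounded denominators and $a-b\in\mathbb Z$. They are nonnegative when $u,v\in\mathcal Oe^{-f/\hbar}$. The coefficients are distributions in $x$ and are $\mathcal D\otimes\overline{\mathcal D}$-linear in $(u,v)$. Differentiating in $\hbar$ and $\bar\hbar$ gives
$$c_{a,b,l}((\theta-a)u,v)=c_{a,b,l+1}(u,v)=c_{a,b,l}(u,(\theta-b)v).$$

Apply Lemma 3.1 to
$$U^\beta=\{u: c_{a,b,l}(u,\cdot)=0\text{ whenever }a<\beta\},$$
and argue symmetrically in $v$. For $u\in V^\alpha$ and $v\in V^{\alpha'}$, only terms with $a\ge\alpha$ and $b\ge\alpha'$ occur. Equality in both forces $\alpha=\alpha'$.

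This proves (5.1) with $S_\alpha=c_{\alpha,\alpha,0}$. The formula extends to $\mathcal M$ by truncating series in $\hbar$. It determines $S_\alpha$, so Proposition 4.1 shows that $S_\alpha$ is global. ∎

### Comparison with the standard polarization

For $0<\alpha\le1$, the standard nearby cycle pairing $\psi S$ on $\mathrm{gr}^\alpha B$ is the coefficient of $|t|^{2\alpha-2}$ in the fibre integral of $u\bar v$. Equivalently, it is a residue of the Mellin transform [Sab2], [Sab3, §3.6].

The Fourier transform of $|t|^{2s-2}$ with kernel $e^{\bar t/\bar\hbar-t/\hbar}$ is $g(s)|\hbar|^{2s}$, where $g(s)=\pi\Gamma(s)/\Gamma(1-s)$. Differentiating in $s$ handles the logarithms. Thus, for $f\not\equiv0$,
$$S_\alpha(u,v)=\psi S(g(\alpha+N)u,v)\qquad(0<\alpha<1),$$
$$S_0(\partial_tu,\partial_tv)=-\psi S(g(1+N)u,v)\qquad(u,v\in \mathrm{gr}^1B). \tag{5.2}$$
Here $g(\alpha)>0$ and $-g(1+N)=\pi N+O(N^2)$.

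Place de Rham complexes in degrees $0,\dots,n$, and put $\mathbb H^w=\mathbb H^w(L,\mathrm{DR}\,\mathcal N^\alpha)$. Integration over $L$ gives a sesquilinear pairing $S_\alpha$ between $\mathbb H^w$ and $\mathbb H^{2n-w}$.

**Proposition 5.2.** Suppose that $Z$ has a Kähler neighbourhood in $L$.

(a) The maps $\mathbb H^w(L,F_p\mathrm{DR}\,\mathcal N^\alpha)\to\mathbb H^w$ are injective.

(b) For all large real $y$, the pairing $S_\alpha(e^{yN}\cdot,\cdot)$ is perfect on $F_p\mathbb H^w\times F_{p+w-n}\mathbb H^{2n-w}$, for all $p$ and $w$.

*Proof.* We use Hodge modules with complex coefficients, viewed through the Rees construction as regular twistor $\mathcal D$-modules [Sab3]. Let $W$ be the monodromy filtration of $N$.

Since $\mathcal O$ is a polarized Hodge module, the primitive parts of $\mathrm{gr}^W_l\mathrm{gr}^\alpha B$ for $0<\alpha\le1$ are pure. They are polarized by $\psi S(N^l\cdot,\cdot)$, with the standard signs. If $f\not\equiv0$, then $\partial_t$ identifies $\mathrm{gr}^1B/\ker N$ with $\mathrm{gr}^0B$, compatibly with $F$ up to a shift [Sa1, §5.1].

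By (5.2), the primitive parts of $\mathrm{gr}^W_l\mathcal N^\alpha$ are therefore pure and polarized by $S_\alpha(N^l\cdot,\cdot)$, up to constants independent of the frame. This is also true when $f\equiv0$. Being a polarized Hodge module is a local condition, and our data are global. So the assertion holds on $L$.

Mochizuki's theorem [Mo1] says that the cohomology of a compactly supported regular polarized pure twistor $\mathcal D$-module on a Kähler manifold is a polarized graded Lefschetz twistor structure. For Hodge modules this includes strictness of $F$.

Apply it to $\mathrm{gr}^W\mathcal N^\alpha$. The weight spectral sequence is then handled as in the direct image theorem [Sa1, §5.3], [Sab3, Chapter 6]. Its $E_1$-page is a polarized bigraded Hodge–Lefschetz structure. The differential $d_1$ commutes with $N$ and the Kähler class and is compatible with the pairing, because all three are defined before passing to $\mathrm{gr}^W$. Hence $E_2$ is again such a structure ([Sa1, Proposition 4.2.2], [Sab3, §2.1]). The higher differentials vanish by weights.

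This gives (a), perfectness of $S_\alpha$ on cohomology, and the following description. Put $F^p=F_{-p}$, and let $G^q\mathbb H^w$ be the orthogonal of $F^{n-q+1}\mathbb H^{2n-w}$. Then $W$ induces the monodromy filtration of $N$ on $\mathbb H^w$. The filtrations $F,G$ make $\mathrm{gr}_l^W\mathbb H^w$ pure of weight $w+l$, and $N$ has type $(-1,-1)$.

Assertion (b) says that
$$e^{yN}F^p\oplus G^{w-p+1}=\mathbb H^w.$$
This is the usual nilpotent orbit argument. Choose a grading $Y$ of $W$ with $[Y,N]=-2N$. As $\lambda\to\infty$, the filtrations $\lambda^YF$ and $\lambda^YG$ converge to the split filtrations on $\mathrm{gr}^W$. Also $\lambda^{-Y}e^N\lambda^Y=e^{\lambda^2N}$. Since complementarity is an open condition, it suffices to treat the split case with $y=1$.

The split case is a sum of $N$-strings. Identify a string with the polynomials in $s$ of degree $\le l$, with $N=d/ds$. The two subspaces then consist of the polynomials divisible by $(s+1)^j$ and by $s^{l+1-j}$, for some $j$. These are complementary. ∎

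## 6. Proof of Theorem A

Filter $\mathcal V$ and $\mathcal L_0$ by the order of pole in $\hbar$. In a frame, the Koszul complex of right multiplication by the $\partial_\nu$ is a filtered free resolution of $\mathcal L_0$ over $\mathcal V$. Indeed, in each power of $\hbar$ it is the Koszul complex of $\xi$ on powers of the ideal $(\xi)$, and the radial homotopy proves exactness.

For a filtered $\mathcal V$-module $\mathcal G$, let $\mathrm{DR}\,\mathcal G$ be the filtered complex $R\mathcal Hom_{\mathcal V}(\mathcal L_0,\mathcal G)$, defined using Rees modules. Locally
$$F_p\mathrm{DR}\,\mathcal G=(F_{p+\bullet}\mathcal G\otimes\Omega^\bullet,d).$$
Change of rings identifies $\mathrm{DR}\,\mathrm{gr}^\alpha\mathcal M$ with the usual filtered de Rham complex of $\mathcal N^\alpha$. It also identifies $F_0\mathrm{DR}\,\mathcal M$ with $R\mathcal Hom_{\mathcal A}(\mathcal L_0,\mathcal M_0)$. In both cases the Koszul resolutions show that the natural map is an isomorphism.

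Put
$$K^\beta_p=R\Gamma(L,F_p\mathrm{DR}\,V^\beta\mathcal M),\qquad K^\beta=R\Gamma(L,\mathrm{DR}\,V^\beta\mathcal M),$$
$$H_0=\mathrm{Ext}^*_{\mathcal A}(\mathcal L_0,\mathcal M_0),\qquad H=H_0\otimes k .$$
Then $H_0=H^*(K_0^\beta)$ for $\beta\le-n$, and $H=\varinjlim H^*(K^\beta)$ as $\beta\to-\infty$.

**Step 1: $K_0^\beta\to K^\beta$ is a quasi-isomorphism for large $\beta$.**

Multiply by a power of $\hbar$. Since $Z$ is compact, it suffices to show locally that $\mathrm{gr}^F_p\mathrm{DR}\,V^\beta B$ is acyclic for $0<\beta\le1$ and large $p$. If $f\equiv0$, this complex is zero.

Otherwise it is a complex of coherent sheaves on which $t$ acts injectively, as multiplication by $f$. The map $t:V^\beta B\to V^{\beta+1}B$ is a filtered isomorphism [Sa1, §3.2]. So the cokernel is $\mathrm{gr}^F_p\mathrm{DR}(V^\beta B/V^{\beta+1}B)$. This is acyclic for large $p$, because $F$ is a good filtration on the $\mathcal D$-module $V^\beta B/V^{\beta+1}B$. Nakayama's lemma proves the claim along $Z$.

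The cones of $K_0^{>\beta}\to K_0^\beta$ have finite-dimensional cohomology, and $H_0$ is finitely generated. It follows that every $H^*(K^\beta)$ is finitely generated over $k_0$.

**Step 2: the connecting maps $\mathbb H^w(\mathrm{DR}\,\mathrm{gr}^\beta\mathcal M)\to H^{w+1}(K^{>\beta})$ vanish.**

The algebroid $\mathcal V[\theta]$ is global and locally free over $\mathcal V$. So we may compute with injective resolutions over $\mathcal V[\theta]$. On $\mathcal V$-linear maps put $\Theta(u)=\theta u-u\theta$. By (F2), this is independent of the frame. It satisfies $[\Theta,\hbar]=\hbar$ and commutes with connecting maps.

The operator $\Theta-\beta$ is nilpotent on the source. Filter the target by the images of $H^{w+1}(K^{\beta'})$ for $\beta'>\beta$. This filtration is separated, since raising $\beta'$ by one multiplies the image by $\hbar$. On its graded pieces $\Theta-\beta$ is invertible. So $\Theta-\beta$ is injective on the target, and the connecting map is zero.

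Thus the modules $V^\beta H:=H^*(K^\beta)$ are lattices in $H$, and
$$\mathrm{gr}^\beta H=\mathbb H^*(\mathrm{DR}\,\mathrm{gr}^\beta\mathcal M).$$

**Step 3: $H^*(K_0^\beta)\to V^\beta H$ is injective.**

Use descending induction on $\beta$, starting from Step 1. Injectivity at the next index, together with Step 2, kills the connecting maps for $K_0^{>\beta}\to K_0^\beta$. We obtain an exact sequence
$$0\to H^*(K_0^{>\beta})\to H^*(K_0^\beta)\to\mathbb H^*(F_0\mathrm{DR}\,\mathrm{gr}^\beta\mathcal M)\to0 .$$
Its last term injects into $\mathrm{gr}^\beta H$ by Proposition 5.2(a). This completes the induction.

Taking $\beta=-n$ gives $H_0\subset H$, so $H_0$ is free. The dimension formula follows from (2.1) and [GS]. ∎

The proof also identifies the leading terms of the lattice $H_0$. For $0\le\alpha<1$ and $p\in\mathbb Z$,
$$\mathrm{im}\big(H_0\cap V^{\alpha+p}H\to\mathrm{gr}^{\alpha+p}H\big)=\hbar^pF_p\mathbb H^*(L,\mathrm{DR}\,\mathcal N^\alpha). \tag{6.1}$$

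## 7. Proof of Theorem B

Until §7.4, fix finitely many compact Kähler branes $L_i$. Now $H_0$ and $H$ denote the cohomology categories of $\mathsf Q_0$ and $\mathsf Q$, and $H_{ij}=\mathrm{Ext}^*_{\mathcal W}(\mathcal L_i,\mathcal L_j)$.

Choose injective resolutions $I_i$ of $\mathcal L_i$ over $\mathcal W[\theta]$, and use the model $\mathsf Q(i,j)=\mathrm{Hom}_{\mathcal W}(I_i,I_j)$. Then $\Theta=[\theta,\cdot]$ is a derivation of this dg category lying over $\hbar\partial_\hbar$.

### 7.1. Flat sections and the Hodge filtration

Let $E$ be a finite-dimensional $k$-space with a lattice $E_0$ and a regular singular connection $\Theta$ with rational exponents. By §6, each $H_{ij}^w$ is an example.

Let $E_{(\beta)}$ be the generalized $\beta$-eigenspace of $\Theta$, and write $N=\Theta-\beta$ on it. Then $V^\beta E=\prod_{\beta'\ge\beta}E_{(\beta')}$. For $a\in E_{(\beta)}$ put
$$a^\nabla=h^{-\beta}e^{-N\log h}a\in E\otimes_kR .$$
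Note that $(\hbar a)^\nabla=a^\nabla$. These elements span a complex vector space
$$E^\nabla\cong\bigoplus_{0\le\alpha<1}E_{(\alpha)},\qquad E^\nabla\otimes_{\mathbb C}R=E\otimes_kR .$$
The functor $E\mapsto E^\nabla$ is exact and commutes with tensor products and duals.

Let $E_{0,\beta}\subset E_{(\beta)}$ be the space of leading terms of $E_0\cap V^\beta E$. Define a rationally indexed filtration
$$F^pE^\nabla=\sum_{\beta\le-p}(E_{0,\beta})^\nabla .$$

This filtration also commutes with tensor products and duals. To see this, choose a basis of $E_0/\hbar E_0$ adapted to $V$, and lift each vector to the same step of $V$. Since $\mathrm{gr}^\beta(E_0/\hbar E_0)=E_{0,\beta}/\hbar E_{0,\beta-1}$, the leading terms give a basis of $E^\nabla$. Any basis of $E_0$ with this property splits $F$, and the property passes to tensor products and duals.

Thus $H^\nabla$ is a graded $\mathbb C$-linear category with a multiplicative filtration $F$ and a derivation $N$. The same constructions apply to $\overline H$.

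We have $H_{ii}=H^*(L_i,k)$. Integration defines a horizontal map $\mathrm{tr}:H_{ii}^{2n}\to k$, which by (6.1) sends the lattice onto $\hbar^{-n}k_0$.

The pairing $\mathrm{tr}(ba)$ between the lattices in $H_{ij}^w$ and $H_{ji}^{2n-w}$ is perfect with values in $\hbar^{-n}k_0$. Indeed, by Theorem A its reduction modulo $\hbar$ is Serre duality. Therefore
$$\big(F^pH_{ij}^{w,\nabla}\big)^\perp=F^{>n-p}H_{ji}^{2n-w,\nabla}. \tag{7.1}$$

### 7.2. Conjugation

Let $J$ be an injective resolution of $\mathcal C$ over $\mathcal W\otimes_k\overline{\mathcal W}\otimes_kR$. The complexes
$$\mathrm{Hom}_{\mathcal W\otimes\overline{\mathcal W}}(I_i\otimes_k\overline{I_j},J)$$
form a dg bimodule. Take global sections in Proposition 4.2; on a compact set this commutes with $\otimes_kR$. We find that the bimodule is quasi-representable on both sides, with generators $\sigma_i$. It therefore defines a quasi-equivalence
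$$\overline{\mathsf Q}^{\,\mathrm{op}}\otimes_kR\simeq\mathsf Q\otimes_kR \tag{7.2}$$
which is the identity on objects. The induced map $c:\overline{H_{ij}}\otimes R\to H_{ji}\otimes R$ is characterized by
$$\sigma_j(1\otimes\bar b)=\sigma_i(c(\bar b)\otimes1).$$

**Proposition 7.1.** In bases of $\overline H^\nabla$ and $H^\nabla$, the matrix of $c$ converges as $h\to0$ to an isomorphism of categories $c_0:(\overline H^\nabla)^{\mathrm{op}}\to H^\nabla$. For large $y$, put $\overline F^q=c_0e^{yN}F^q\overline H^\nabla$. Then
$$H^{w,\nabla}=\bigoplus_{p+q=w}F^p\cap\overline F^q . \tag{7.3}$$

*Proof.* Let $a\in H_{ij}^w$ and $b\in H_{ij}^{2n-w}$. The defining property of $c$ gives
$$\sigma_j(a\otimes\bar b)=\pm\,\sigma_i(c(\bar b)a\otimes1).$$
Under Proposition 4.2 this is the class $\pm\mathrm{tr}(c(\bar b)a)$ in $H^{2n}(L_i,R)=R$.

Suppose that $a$ and $b$ lie in the generalized eigenspaces for $\alpha,\alpha'\in[0,1)$. Use §§3–6 with $L=L_i$ and $M=L_j$. Then $a$ and $b$ are classes with coefficients in $V^\alpha\mathcal M$ and $V^{\alpha'}\mathcal M$.

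Put $\gamma^\pm=\alpha+\alpha'\pm\epsilon$, with $\epsilon\le\frac12$ as in Lemma 5.1. Apply $R\mathcal Hom_{\mathcal V\otimes\overline{\mathcal V}}(\mathcal L_0\otimes\overline{\mathcal L_0},\cdot)$ to
$$\mathcal C|_L\longrightarrow\mathcal C/\mathcal C^{\gamma^+}\longleftarrow\mathcal C^{\gamma^-}/\mathcal C^{\gamma^+}.$$
Locally this functor is the real de Rham complex. Let $R^\gamma\subset R$ consist of the functions that are $O(h^\gamma)$. By Proposition 4.2 and the Poincaré lemma for families of distributions, we get the constant sheaves
$$R\longrightarrow R/R^{\gamma^+}\longleftarrow R^{\gamma^-}/R^{\gamma^+}.$$
For the last term, top cohomology is computed by integrating currents over $L$. Formula (5.1) now gives
$$\pm\mathrm{tr}(c(\bar b)a)=\delta_{\alpha\alpha'}h^{2\alpha}S_\alpha(h^{2N}a,b)+O(h^{\alpha+\alpha'+\epsilon}).$$
Since $N$ is self-adjoint, it follows that
$$\pm\mathrm{tr}\big(c(\bar b^\nabla)a^\nabla\big)\longrightarrow\delta_{\alpha\alpha'}S_\alpha(a,b)\qquad(h\to0).$$

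The trace pairing is constant and perfect in flat bases, so $c$ has a limit $c_0$. The limit is multiplicative. It is invertible because the $S_\alpha$ are perfect.

By (6.1) and Proposition 5.2(b), the trace pairs $F^pH_{ij}^{w,\nabla}$ perfectly with $\overline F^{\,p+n-w}H_{ji}^{2n-w,\nabla}$. Put $w'=2n-w$ and $q=p+n-w$. By (7.1), this says that
$$H_{ji}^{w',\nabla}=\overline F^q\oplus F^{>w'-q}\quad\text{for all }q .$$
So the two filtrations are $w'$-opposed, which is (7.3). ∎

Both filtrations are multiplicative. Hence composition preserves the bigrading (7.3).

### 7.3. Vanishing of the obstructions

Let $C^{r,s}$ be the space of Hochschild cochains of $H$ with $r$ inputs and internal degree $s$, and let $\delta$ be the Hochschild differential. The cochains of $H_0$ form a lattice $C_0^{r,s}$, and $\delta$ is horizontal.

By §7.1, $C^\nabla$ is the Hochschild complex of $H^\nabla$ with its induced filtration $F$. By (7.3), $(C^{r,s})^\nabla$ is bigraded with $p+q=s$, and $\delta$ preserves the bigrading. In particular, $\delta$ is strict for $F$.

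**Lemma 7.2.** Let $x\in C_0$ be a cocycle.

(a) If $x$ is a coboundary in $C$, then it is a coboundary in $C_0$.

(b) If its class in $H^*(C)$ is horizontal, then that class has a representative in $C_0\cap V^0C$. In particular, it lies in $F^0H^*(C^\nabla)$.

*Proof.* Suppose that $x\in V^\beta C$ and that its leading term $x_\beta\in C_{0,\beta}$ is a coboundary. Apply strictness of $\delta$ in the summand of $C^\nabla$ with exponents in $\beta+\mathbb Z$. It gives $x_\beta\in\delta C_{0,\beta}$. So subtracting an element of $\delta(C_0\cap V^\beta C)$ moves $x$ into $V^{>\beta}C$.

In case (a), repeat this indefinitely; the corrections converge in $C_0$. In case (b), repeat it as long as $\beta<0$. ∎

We recall the invariance of the first obstruction to formality; compare [Ka].

**Lemma 7.3.** Work over a commutative $\mathbb Q$-algebra. Let $\mu,\mu'$ be minimal $A_\infty$-structures whose operations of arity $3,\dots,r-1$ vanish. Then the linear part of any $A_\infty$-isomorphism between them carries the Hochschild class $[\mu_r]$ to $[\mu_r']$.

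*Proof.* We may assume that the linear part is the identity. The isomorphism is then $e^\lambda$, where the coderivation $\lambda$ has components of arity at least two. Modulo arities greater than $r$,
$$\mu_r'-\mu_r=\frac{e^{\mathrm{ad}\lambda}-1}{\mathrm{ad}\lambda}\,[\lambda,\mu_2].$$
The operator on the right is the identity plus terms that raise arity. Inverting it gives $\mu_r'-\mu_r=[\lambda_{r-1},\mu_2]$. ∎

**Proposition 7.4.** Let $\mu$ be a minimal model of $\mathsf Q_0$ with $\mu_3=\dots=\mu_{r-1}=0$, where $r\ge3$. Then $\mu_r$ is a coboundary in $C_0$.

*Proof.* Let $o$ be the class of $\mu_r$ over $k$. The morphism modules of a minimal model are free. So, after any extension of scalars, a quasi-equivalence that is the identity on objects induces an $A_\infty$-isomorphism of minimal models, and Lemma 7.3 applies.

First take $k[\varepsilon]/\varepsilon^2$. The map $1+\varepsilon\Theta$ is an automorphism of $\mathsf Q[\varepsilon]$ lying over $1+\varepsilon\hbar\partial_\hbar$. Lemma 7.3 gives $\Theta o=0$. Hence $o$ lies in $H^*(C^\nabla)$ and $No=0$.

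By Lemma 7.2(b), $o\in F^0$. Conjugating the representative found there shows that the obstruction $\bar o$ of $\overline{\mathsf Q}^{\,\mathrm{op}}$ also lies in $F^0$. It too is killed by $N$.

Next apply Lemma 7.3 to (7.2). It gives $c(\bar o)=o$ over $R$. If $x$ and $\bar x$ are flat cocycles representing these classes, then
$$c(\bar x)-x\in\delta(C^\nabla)\otimes_{\mathbb C}R .$$
This is a linear condition in a finite-dimensional complex vector space, so it survives the limit $h\to0$. Hence
$$o=c_0(\bar o)=c_0e^{yN}(\bar o)\in\overline F^0 .$$

Thus $o\in F^0\cap\overline F^0$. But $o$ lies in a bigraded space with $p+q=2-r<0$. Therefore $o=0$, and Lemma 7.2(a) finishes the proof. ∎

### 7.4. Conclusion

Now allow any set of compact Kähler branes. We use the following observation.

*A Hochschild cocycle of $H_0$ is a coboundary if its restriction to every finite set of objects is a coboundary.*

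Indeed, the primitives on finite sets form a cofiltered system of nonempty cosets in finitely generated $k_0$-modules. Such modules are linearly compact, so the inverse limit is nonempty.

By Theorem A, the morphism modules of $H_0$ are free. So $\mathsf Q_0$ has a minimal model $\mu$ over $k_0$. Suppose that $\mu_3=\dots=\mu_{r-1}=0$. Proposition 7.4 and the observation show that $\mu_r$ is a coboundary. An $A_\infty$-isomorphism which differs from the identity only in arity $r-1$ then removes $\mu_r$. These isomorphisms converge arity by arity, and we obtain
$$\mathsf Q_0\simeq H_0 .$$

It remains to trivialize $H_0$. Choose $k_0$-bases of its morphism modules, and let $\partial_\hbar$ act coefficientwise. Then $\partial_\hbar\mu_2$ is a Hochschild cocycle.

On each finite set of objects this cocycle is a coboundary over $k$, because $\hbar^{-1}\Theta$ is a derivation lying over $\partial_\hbar$. By Lemma 7.2(a) and the observation, it is a coboundary over $k_0$. Thus $H_0$ has a derivation $\partial_\hbar+b$, with $b$ a $k_0$-linear cochain of degree zero.

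This connection has no pole. Its horizontal sections form a $\mathbb C$-linear subcategory which spans $H_0$ freely and maps isomorphically onto $H_0/\hbar H_0=H^*(\mathsf D)$. Hence
$$\mathsf Q_0\simeq H^*(\mathsf D)\otimes_{\mathbb C}k_0 .$$
The remaining assertions of Theorem B follow from (2.1). ∎
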